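\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath, amssymb, mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\nC}{\mathbf{C}}
\newcommand{\nP}{\mathbf{P}}
\newcommand{\nE}{\mathbf{E}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sH}{\mathscr{H}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\corank}{corank}

\begin{document}

\title[Betti numbers of generic Gorenstein algebras]{Betti numbers of generic Gorenstein algebras\\ via nodal curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

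\begin{abstract}
We determine all graded Betti numbers of the apolar algebra of a general complex form of odd degree $s \geq s_0$ in any number of variables, where $s_0$ is an absolute constant. They are the numbers conjectured by Boij, apart from a single ghost term in an explicit list of cases where parity forces one. The main point is the middle of the resolution when the number of variables is odd. We control it by specializing to forms supported on nodal unions of rational normal curves.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $S$ be the homogeneous coordinate ring of $\nP^n$ over $\nC$, and let $F \in S_s^{\vee}$ be a general form of degree $s \geq 2$ in the dual variables. The \emph{apolar algebra} $A=S/F^{\perp}$ is the generic Artinian Gorenstein algebra of embedding dimension $n+1$ and socle degree $s$. Its Hilbert function is as large as Gorenstein symmetry allows \cite{Iarrobino}. Put $K_{i,j}(A):=\Tor_i^S(A,\nC)_{i+j}$ and $\kappa_{i,j}(A):=\dim K_{i,j}(A)$. If $s$ is even, then the Hilbert function determines these numbers. If $s=2d+1$, then it only determines the differences $\kappa_{q+1,d}(A)-\kappa_{q,d+1}(A)$. Boij's conjecture \cite[Conjecture 3.13]{Boij} from 1999 predicts that the minimal free resolution of $A$ has no \emph{ghost terms}, that is, no summands shared by consecutive free modules (see also \cite[Section 1]{MMN}). This amounts to
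\begin{equation}\label{eq:boij}
K_{q+1,d}(A)=0~~\text{ for $q \geq n/2$}.
\end{equation}
One correction is known to be necessary. For $n \equiv 2 \pmod 4$, the middle map of the resolution is skew-symmetric \cite{BE, Kunte}, and parity can force a ghost term.

\medskip

Already the case $d=1$ is substantial: it follows from Voisin's theorem \cite{Voisin1, Voisin2} on Green's conjecture, by taking an Artinian reduction of a general canonical curve of genus $n+3$. For arbitrary $d$ and $n \geq 3$, Boij--De Negri--De Stefani--Rossi \cite{BDDR} settled the first step of the resolution by showing that $F^{\perp}$ is generated in degree $d+1$. The closest earlier result is due to Migliore--Mir\'o-Roig \cite[Proposition 3.13 and Remark 3.14]{MM}. Assuming that $d$ is very large compared to $n$, they proved (\ref{eq:boij}) for $n$ odd and obtained a partial answer for $n$ even. The hardest case of (\ref{eq:boij}) is the central one, $n=2p$ and $q=p$, where it asserts that the resolution is pure. Our main result decides this case for all but finitely many socle degrees, with no condition relating $d$ to $n$. Call a pair $(p,d)$ \emph{exceptional} if $p$ is odd and $p+d+1$ is divisible by a power of $2$ greater than $p$.

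\begin{theorem}\label{thm:central}
There is an absolute constant $d_0$ with the following property. Let $d \geq d_0$ and $p \geq 1$, and let $A$ be the apolar algebra of a general form of degree $2d+1$ in $2p+1$ variables. Then
$$
\kappa_{p+1,d}(A)=\kappa_{p,d+1}(A)=\begin{cases} 1 & \text{if $(p,d)$ is exceptional,} \\ 0 & \text{otherwise.} \end{cases}
$$
\end{theorem}

Thus, outside the exceptional cases, $A$ has a pure resolution with degree sequence
$$
(0,~d+1, \ldots, d+p,~d+p+2, \ldots, d+2p+1,~2d+2p+2).
$$
No pair with $p$ even or $d$ odd is exceptional. As far as we know, for no fixed $d \geq 2$ was such an algebra known to exist for infinitely many $p$.

\medskip

To explain the difficulty, put $E_q:=\Omega_{\nP^n}^q(q+d+1)$ and $V_q:=H^0(\nP^n, E_q)$. Then
\begin{equation}\label{eq:r_q}
\dim V_q = \binom{n}{q} r_q,~~\text{ where }~~r_q:=\binom{n+d}{n}\frac{n+d+1}{q+d+1}.
\end{equation}
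The group $K_{q+1,d}(A)$ is the left kernel of the pairing
$$
B_F \colon V_q \times V_{n-q} \longrightarrow \nC,~~(\alpha, \beta) \longmapsto F(\alpha \wedge \beta),
$$
which is a \emph{Young flattening} in the sense of Landsberg--Ottaviani \cite{LO}. The method of \cite{MM} rests on Hirschowitz--Simpson's theorem \cite{HS} on the resolution of many general points. In our terms, one takes $F$ to be a sum of evaluations at $j$ general points. If $V_q$ injects into the sum of the fibers at these points while $V_{n-q}$ surjects onto the corresponding sum, then the left kernel vanishes. This requires $r_q \leq j \leq r_{n-q}$. In the central case the two bounds coincide, and usually they are not integers. One then has to show that a bilinear form stays nondegenerate on an unknown proper subspace, and maximal rank of the evaluation maps says nothing about this.

\medskip

We get around the unknown subspace by producing forms that work for \emph{every} subspace. The wedge product on $\wedge^p \nC^{2p}$ has many isotropic subspaces, but a general diagonal form is nondegenerate on any given one. We show that a suitable family of diagonal forms, and a skew-symmetric substitute, arise as Schur complements from polynomially many forms of the shape $g\alpha \wedge \beta$ with $g \in \GL_{2p}$ (Proposition \ref{prop:network}). These in turn occur in geometry. The bundle $\Omega_{\nP^n}^1$ is projectively trivial along a rational normal curve, and every $g$ is a limit of transports along chains of such curves. So we can build a nodal curve of polynomial size that produces the desired forms on the fiber of $E_p$ at a marked point (Proposition \ref{prop:curve}). We then take general translates of this curve, few enough to act independently but so many that the remaining sections are detected at the marked points. In the skew-symmetric case, Lov\'asz's matroid parity theorem \cite{Lovasz} shows that the parity defects of different translates do not add up.

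\medskip

Together with the simpler case of odd $n$, this gives the whole Betti table.

\begin{theorem}\label{thm:betti}
There is an absolute constant $d_0$ with the following property. Let $d \geq d_0$ and $n \geq 1$, and let $A$ be the apolar algebra of a general form of degree $2d+1$ in $n+1$ variables. Then
$$
\kappa_{q+1,d}(A)=\kappa_{n-q,d+1}(A)=\binom{n}{q}\binom{n+d}{n}\frac{(n+d+1)(n-2q)}{(q+d+1)(n-q+d+1)}~~\text{ for $0 \leq q < n/2$}.
$$
The only other nonzero Betti numbers are $\kappa_{0,0}(A)=\kappa_{n+1,2d+1}(A)=1$ and, when $n=2p$ with $(p,d)$ exceptional, $\kappa_{p+1,d}(A)=\kappa_{p,d+1}(A)=1$.
\end{theorem}

The right number of translates exists because of the following approximate interpolation theorem. We say that a finite set $Z \subseteq \nP^n$ is \emph{independent} for $E_q$ if $V_q \to H^0(Z, E_q|_Z)$ is surjective.

\begin{theorem}\label{thm:interpolation}
For every $a \geq 1$ there is $d(a)$ with the following property. Let $n \geq 4$, $d \geq d(a)$, $0 \leq q \leq n$, and $\varepsilon:=1/(n^a d)$. Let $Z \subseteq \nP^n$ be a set of $b$ points independent for $E_q$, where $1 \leq b \leq n^a d$. Then for general $\gamma_1, \ldots, \gamma_j \in \SL_{n+1}$, the evaluation map
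$$
V_q \longrightarrow \bigoplus_{i=1}^j H^0(\gamma_i Z, E_q|_{\gamma_i Z})
$$
is surjective if $jb \leq (1-\varepsilon)r_q$ and injective if $jb \geq (1+\varepsilon)r_q$.
\end{theorem}

For $d \geq n$, this follows from the stationarity lemma of Blomenhofer--Casarotti \cite{BC}. That lemma loses a number of points comparable to the rank of $E_q$, which can be exponential in $n$. For $d \leq n$ we therefore use a probabilistic argument. The constant $d_0$ is effective but large, and we do not settle the cases $2 \leq d < d_0$ (see Remark \ref{rem:open}).

\medskip

Section \ref{sec:prelim} contains the linear algebra and the facts on rational normal curves that we need. In Section \ref{sec:main}, we deduce Theorems \ref{thm:central} and \ref{thm:betti} from Theorem \ref{thm:interpolation}, which is proved in Section \ref{sec:interpolation}. The ground field is $\nC$ throughout.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
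\section{Preliminaries}\label{sec:prelim}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Young flattenings}
Put $W:=S_1$ and $M:=\Omega_{\nP^n}^1(1)$, so that $E_q=(\wedge^q M)(d+1)$. The wedge product gives a perfect pairing $E_q \otimes E_{n-q} \to \sO_{\nP^n}(2d+1)$. By Bott's theorem, $V_q$ is an irreducible $\SL(W)$-module with dimension given by (\ref{eq:r_q}). The exact sequence
\begin{equation}\label{eq:koszul}
0 \longrightarrow \wedge^{q+1}M \longrightarrow \wedge^{q+1}W \otimes \sO_{\nP^n} \longrightarrow (\wedge^q M)(1) \longrightarrow 0
\end{equation}
shows that $E_q(-d)$ is globally generated and that $S_d \otimes \wedge^{q+1}W \to V_q$ is surjective. Recall that $(F^{\perp})_d=0$ for a general $F \in S_{2d+1}^{\vee}$.

\begin{lemma}\label{lem:flattening}
Let $F \in S_{2d+1}^{\vee}$ satisfy $(F^{\perp})_d=0$, where $d \geq 1$, and put $A:=S/F^{\perp}$.\\
$(1)$ $K_{i,j}(A)=0$ unless $j \in \{d, d+1\}$ or $(i,j) \in \{(0,0), (n+1, 2d+1)\}$.\\
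$(2)$ $K_{q+1,d}(A) \cong K_{n-q,d+1}(A)^{\vee}$ is the left kernel of $B_F \colon V_q \times V_{n-q} \to \nC$.\\
$(3)$ If $\kappa_{q+1,d}(A) \leq 1$, then $K_{i,d}(A)=0$ for all $i \geq q+2$.
\end{lemma}

\begin{proof}
Gorenstein duality $K_{i,j}(A) \cong K_{n+1-i, 2d+1-j}(A)^{\vee}$ gives $(1)$ and the isomorphism in $(2)$. Since $F^{\perp}$ starts in degree $d+1$, its Koszul complex gives
$$
K_{q+1,d}(A) = V_q \cap \big(\wedge^q W \otimes (F^{\perp})_{d+1}\big) \subseteq \wedge^q W \otimes S_{d+1}.
$$
So $\alpha \in V_q$ lies in $K_{q+1,d}(A)$ if and only if $F(f \cdot \lambda(\alpha))=0$ for all $f \in S_d$ and $\lambda \in \wedge^q W^{\vee}$. Under $\wedge^q W^{\vee} \cong \wedge^{n-q+1}W$, contraction with $\lambda$ is the wedge product with the corresponding section of $(\wedge^{n-q}M)(1)$. The products $f\lambda$ span $V_{n-q}$, so $(2)$ follows. A single nonzero element of a free module has no syzygies, which gives $(3)$.
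\end{proof}

\subsection{Bilinear forms}
In this subsection and the next, $n=2p \geq 4$ and $\sigma:=(-1)^p$. A \emph{form} on a vector space is a bilinear form $B$ with $B(y,x)=\sigma B(x,y)$. Put $\delta:=0$ if $p$ is even and $\delta:=1$ if $p$ is odd. Let $U:=\nC^n$ with basis $e_1, \ldots, e_n$, and let $\Lambda:=\wedge^p U$ with the usual basis $e_I$. The wedge product is a nondegenerate form $\langle~,~\rangle$ on $\Lambda$.

\medskip

If $B_0, B_1$ are forms on one vector space, then
\begin{equation}\label{eq:corank}
\corank(B_0+tB_1) \leq \corank(B_1|_{\ker B_0})~~\text{ for general $t \in \nC$}.
\end{equation}
To see this, choose a basis extending one of $\ker B_0$, divide the rows indexed by the latter by $t$, and let $t \to 0$.

\medskip

We use the following consequence of Lov\'asz's min-max theorem \cite{Lovasz}. Take a family of two-dimensional subspaces (``planes'') of a finite dimensional vector space, and let $\nu$ be the largest number of them whose sum is direct. Then there are a subspace $K$ and subspaces $A_1, \ldots, A_u \supseteq K$ such that every plane of the family meets $K$ nontrivially or lies in some $A_t$, and
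\begin{equation}\label{eq:lovasz}
\nu \geq \dim K + \sum_{t=1}^u \lfloor \dim (A_t/K)/2 \rfloor.
\end{equation}
The theorem is usually stated for finite families. The general case follows by Noetherianity: we may discard the $A_t$ with $\dim (A_t/K) \leq 1$, so that $u \leq \nu$, and each plane imposes a closed condition on $(K, A_1, \ldots, A_u)$.

\begin{lemma}\label{lem:parity}
Let $\pi_1, \ldots, \pi_{4k} \colon N \to \Lambda$ be linear maps, any $k$ of which are jointly injective. If $\dim N \geq 2k$, then there are forms $Q_i$ on $\Lambda$ such that $\corank (\sum_i \pi_i^* Q_i) \leq \delta$.
\end{lemma}

\begin{proof}
Let $O_i \subseteq N^{\vee}$ be the image of $\pi_i^{\vee}$. Any $k$ of the $O_i$ span $N^{\vee}$. If $p$ is even, choose a basis of $N^{\vee}$ inside $\bigcup O_i$ and take the sum of the squares.

Let $p$ be odd, and put $m:=\dim N$. Consider the family of all planes contained in some $O_i$. It is enough to show $\nu \geq \lfloor m/2 \rfloor$, because $\nu$ independent planes give a form of the required shape and of rank $2\nu$. Take $K, A_t$ as in (\ref{eq:lovasz}), and put $m':=m-\dim K$. Call $i$ \emph{small} if the image of $O_i$ in $N^{\vee}/K$ has dimension at most one. If $k$ indices are small, then $m' \leq k$ and $\nu \geq \dim K \geq m/2$. So assume that more than $3k$ indices are not small. For such an index $i$, a general plane in $O_i$ meets $K$ trivially. As the Grassmannian is irreducible, $O_i$ lies in some $A_t$, and we assign $i$ to one such $A_t$. If some $A_t$ receives $k$ indices, then $A_t=N^{\vee}$ and $\nu \geq \dim K + \lfloor m'/2 \rfloor \geq \lfloor m/2 \rfloor$. Otherwise, the $A_t$ that receive an index can be split into two groups, each receiving at least $k$ indices. Each group spans $N^{\vee}$, and each of its members has $\dim(A_t/K) \geq 2$. Since $\lfloor x/2 \rfloor \geq x/3$ for integers $x \geq 2$, we get $\nu \geq \dim K + 2m'/3 \geq m/2$.
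\end{proof}

\subsection{Networks}
A \emph{network} is a finite directed multigraph without loops, with a distinguished vertex $0$ and a \emph{label} $g_e \in \GL(U)$ on each edge $e$. The vertices other than $0$ are \emph{internal}. An edge $e \colon u \to v$ defines a form on $\bigoplus_v \Lambda$ by
$$
\Phi_e(\alpha, \beta):=\langle g_e \alpha_u, \beta_v \rangle + \langle \alpha_v, g_e \beta_u \rangle,
$$
where $g_e$ acts on $\Lambda$ by $\wedge^p g_e$. For complex \emph{weights} $h=(h_e)$, put $\Phi_h:=\sum h_e \Phi_e$. We call $h$ \emph{admissible} if $\Phi_h$ is nondegenerate on $\bigoplus_{v \neq 0} \Lambda$. The orthogonal complement of this subspace then projects isomorphically onto the summand at $0$. The restriction of $\Phi_h$ to it is thus a form $Q_h$ on $\Lambda$, the Schur complement.

\medskip

Equip $\Lambda \oplus \Lambda^{\vee}$ with the pairing $((x,\lambda), (x', \lambda')) \mapsto \lambda(x')-\sigma \lambda'(x)$. A \emph{Lagrangian} is an isotropic subspace of dimension $\dim \Lambda$. The graph $\Gamma(Q):=\{(x, Q(x, \cdot))\}$ of a form $Q$ is an example. We say that a network is \emph{flexible} if for every Lagrangian $\sL$ there is an admissible $h$ with $\dim (\sL \cap \Gamma(Q_h)) \leq \delta$.

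\begin{lemma}\label{lem:flexible}
$(1)$ For a fixed graph, flexibility is a Zariski open condition on the classes of the labels in $\PGL(U)$.\\
$(2)$ Fix a flexible network. Let $\pi \colon N \to \Lambda$ be a linear map, $B$ a form on $N$, and $Q$ a form on $\Lambda$. Then $\corank(B+\pi^*Q_h) \leq \corank(B+\pi^*Q)$ for some admissible $h$.
\end{lemma}

\begin{proof}
$(1)$ Rescaling a label can be absorbed in the weight. The pairs $((g_e), \sL)$ for which no suitable $h$ exists form a closed set. Its projection to the space of labels is closed, since the Lagrangians form a projective variety.

$(2)$ Put $N_0:=\ker B \cap \ker \pi$ and $\sL:=\{(\pi x, \lambda) \mid x \in N,~B(x, \cdot)+\lambda \circ \pi=0\}$. Then $\sL$ is isotropic. The map $N \oplus \Lambda^{\vee} \to N^{\vee}$ given by $(x, \lambda) \mapsto B(x,\cdot)+\lambda \circ \pi$ has image $N_0^{\perp}$. Its kernel therefore has dimension $\dim \Lambda + \dim N_0$, and maps onto $\sL$ with kernel $N_0$. Hence $\sL$ is a Lagrangian. For every form $Q'$ on $\Lambda$, the map $x \mapsto (\pi x, Q'(\pi x, \cdot))$ gives
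$$
\ker(B+\pi^*Q')/N_0 \cong \sL \cap \Gamma(Q').
$$
So $\corank(B+\pi^*Q) \geq \dim N_0$, while $\corank(B+\pi^*Q_h) \leq \dim N_0+\delta$ for some $h$. When $\delta=1$, the two coranks have the same parity, and the inequality follows in this case too.
\end{proof}

Although $\dim \Lambda$ is exponential in $n$, there are small flexible networks. The passage from formulas to graphs in the next proof is a standard device of algebraic complexity, going back to Valiant \cite{Valiant}.

\begin{proposition}\label{prop:network}
There is a flexible network with $O(n^4)$ vertices and edges.
\end{proposition}

\begin{proof}
A \emph{program} is an acyclic directed multigraph with one source and one sink, distinct from each other, whose arcs carry labels $g_e \in \GL(U)$ and weights $h_e \in \nC$. Its \emph{value} is the endomorphism $T$ of $\Lambda$ obtained by composing the operators $h_e \wedge^p g_e$ along each path from the source to the sink and summing over the paths. Joining programs in parallel or in series adds or multiplies their values, and the numbers of arcs add. Reversing the arcs and transposing the labels transposes the value.

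\medskip

From a program we make a network with two internal vertices $v^-, v^+$ for each vertex $v$. An arc $e \colon u \to v$ gives an edge $u^- \to v^+$ with label $g_e$ and weight $-h_e$. We add the following edges with identity label: $v^- \to v^+$ with weight $1$ for each $v$, $0 \to \mathrm{source}^+$ with weight $-1$, and $\mathrm{sink}^- \to 0$ with weight $1$. On the internal summands, $\Phi_h$ pairs the $v^-$ with the $v^+$ through a block triangular matrix with invertible diagonal blocks. So the weights are admissible. If $\alpha$ is orthogonal to the summands at all $v^+$, then $\alpha_{\mathrm{source}^-}=\alpha_0$ and $\alpha_{v^-}=\sum_{e \colon u \to v} h_e g_e \alpha_{u^-}$ for the other $v$. Thus $\alpha_{\mathrm{sink}^-}=T\alpha_0$, and the Schur complement is
\begin{equation}\label{eq:response}
(x, y) \longmapsto \langle Tx, y \rangle + \sigma \langle Ty, x \rangle.
\end{equation}

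\medskip

We now build the programs that we need. Let $\Pi_i$ be the coordinate projection onto the span of the $e_I$ with $i \in I$. It equals $\wedge^p g - 1$, where $g$ doubles $e_i$ and fixes the other basis vectors. For $i \neq j$, let $X_{ij}$ send $e_I$ to $e_{(I \setminus j) \cup i}$ if $j \in I$ and $i \notin I$, and to $0$ otherwise. It equals $(\wedge^p g - 1) \circ \wedge^p g'$, where $g$ is the elementary matrix with $ge_j=e_j+e_i$, and $g'$ changes the signs of the basis vectors with index strictly between $i$ and $j$. So $\Pi_i$ and $X_{ij}$ need $O(1)$ arcs. Put $w(I):=\sum_{i \in I} 2^i$. The operator
$$
D_t:=\prod_{i=1}^n \big(1+(t^{2^i}-1)\Pi_i\big) \colon e_I \longmapsto t^{w(I)}e_I
$$
needs $O(n)$ arcs, and only the weights depend on $t$.

Let $J_k e_I$ be the sum of the $e_{I'}$ with $|I \setminus I'|=k$. These are the adjacency operators of the Johnson scheme. We have $J_0=1$, $J_1=\sum_{i \neq j} X_{ij}$, and the usual recursion
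$$
J_1J_k=(k+1)^2J_{k+1}+2k(p-k)J_k+(p-k+1)^2J_{k-1}.
$$
Hence $J_p \colon e_I \mapsto e_{I^c}$ is a polynomial of degree $p$ in $J_1$, and it needs $O(n^4)$ arcs. Up to a sign independent of $I$, we have $\langle e_{I^c}, e_I \rangle=\prod_{i \in I}(-1)^i$. Composing $J_p$ with $\pm \wedge^p \operatorname{diag}((-1)^i)$ therefore gives an operator $\star$ such that $\langle \star e_I, e_{I'} \rangle$ is $1$ for $I=I'$ and $0$ otherwise.

Order the $p$-subsets by letting $I<I'$ if the least element of their symmetric difference lies in $I'$, and put $\Sigma e_I:=\sum_{I'>I} e_{I'}$. The operator $1+X_{j,j+1}-(1-\Pi_j)\Pi_{j+1}$ replaces $j+1$ by $j$ in $I$ when this is possible, and fixes $e_I$ otherwise. By bubble sort, a fixed product $R_i$ of at most $n^2$ such operators replaces $I \cap [i,n]$ by the initial segment of $[i,n]$ of the same size and keeps the rest of $I$. With $R_{n+1}:=1$, we have
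$$
\Sigma = \sum_{i=1}^n R_{i+1}^{\mathsf{T}} \, \Pi_i R_i (1-\Pi_i).
$$
Indeed, the $i$-th term kills $e_I$ if $i \in I$. If $i \notin I$, it sends $e_I$ to the sum of all $e_{I'}$ such that $I'$ contains $i$ and agrees with $I$ below $i$. Thus $\Sigma$ needs $O(n^3)$ arcs.

\medskip

Take the network of a program for $T=\star D_t^2$ if $p$ is even and for $T=\star D_t \Sigma D_t$ if $p$ is odd. Its graph and labels do not depend on $t$. By (\ref{eq:response}), its Schur complements include the forms $Q(D_t x, D_t y)$, where the matrix of $Q$ is twice the identity if $p$ is even, and is skew-symmetric with all entries above the diagonal equal to $1$ if $p$ is odd. A skew-symmetric matrix of this shape and of even size has Pfaffian $1$. Hence every principal submatrix of $Q$ has corank at most $\delta$.

Let $\sL$ be a Lagrangian. The one-parameter group $\tau_t(x, \lambda):=(D_t x, \lambda \circ D_t^{-1})$ preserves the pairing and maps the graph of $Q(D_t \cdot, D_t \cdot)$ to $\Gamma(Q)$. Its weights $\pm w(I)$ are pairwise distinct, so the invariant Lagrangian $\sL_0:=\lim_{t \to 0} \tau_t \sL$ is spanned by coordinate vectors. It contains exactly one of $e_I, e_I^{\vee}$ for each $I$. Then $\sL_0 \cap \Gamma(Q)$ is the kernel of the principal submatrix of $Q$ indexed by the $I$ with $e_I \in \sL_0$. By semicontinuity, $\dim(\tau_t \sL \cap \Gamma(Q)) \leq \delta$ for general $t$. So the network is flexible.
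\end{proof}

\subsection{Chains of rational normal curves}
Let $n \geq 2$, and let $C \cong \nP^1$ be a rational normal curve in $\nP^n$. Then $M|_C \cong \sO_{\nP^1}(-1)^{\oplus n}$. Hence the fibers of $M$ at two points $y, y' \in C$ are identified canonically up to a scalar. We call this identification the \emph{transport} along $C$. The group $\PGL(W)$ acts transitively on rational normal curves with $k \leq 3$ distinct ordered points. The stabilizer of $k$ linearly independent points is connected, so the rational normal curves through these points form an irreducible family.

A \emph{chain} of length $k$ from $y$ to $y'$ consists of points $y=y_0, y_1, \ldots, y_k=y'$ with $y_{i-1} \neq y_i$ and rational normal curves $C_i$ through $y_{i-1}$ and $y_i$. These chains form an irreducible variety. Composing transports maps it to the $\PGL_n$-torsor of isomorphisms $M_y \to M_{y'}$ up to scalar.

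\begin{lemma}\label{lem:transport}
For $y \neq y'$, the transport map on chains of length $n^2$ from $y$ to $y'$ is dominant.
\end{lemma}

\begin{proof}
Let $H_k(y,y')$ be the closure of the image for length $k$. It is irreducible, and its dimension $h_k$ does not depend on the pair $y \neq y'$. If $y,z,y'$ are distinct and $\tau$ is the transport along a curve from $z$ to $y'$, then $\tau H_k(y,z) \subseteq H_{k+1}(y,y')$. So $h_k \leq h_{k+1}$, and it suffices to show that equality forces $h_k=n^2-1$.

If $h_k=h_{k+1}$, then $H_k(y,z)$ is stable under $\tau^{-1}\tau' \in \PGL(M_z)$ for any two such transports $\tau, \tau'$ from $z$ to $y'$. By continuity, this also holds for $y'=y$. The stabilizer of $z$ in $\PGL(W)$ surjects onto $\PGL(M_z)$ and permutes these elements by conjugation. So they generate a normal subgroup. It is nontrivial. Indeed, let $\gamma \neq 1$ be a projective transformation fixing $z$ and every point of a hyperplane that contains $y'$ but not $z$. It acts by a scalar on $M_z$ but not on $M_{y'}$, so a curve through $z, y'$ and its image under $\gamma$ have different transports. As $\PGL(M_z)$ is simple, $H_k(y,z)$ is the whole torsor.
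\end{proof}

\subsection{A binomial estimate}
The following lemma lets us choose all lower bounds on $d$ independently of $n$.

\begin{lemma}\label{lem:binomial}
Fix $c>0$. If $n \geq 4$ and $d$ is large in terms of $c$ alone, then $\binom{n+d}{n} \geq n^c d^3$. If moreover $d \geq n$, then $\binom{n+d}{n} \geq 2^n n^c d^3$.
\end{lemma}

\begin{proof}
For $d \geq n$, we have
$$
\binom{n+d}{n}=\binom{2n}{n}\prod_{i=1}^n \frac{d+i}{n+i} \geq \frac{4^n}{2n+1}\Big(\frac{d+n}{2n}\Big)^n \geq \frac{4^n}{2n+1}\Big(\frac{d}{2n}\Big)^4,
$$
and $(2n+1)n^{c+4}/2^n$ is bounded. For $d \leq n$ and $t:=\lfloor \sqrt{d} \rfloor$, we have $\binom{n+d}{n} \geq (n/t)^t \geq n^{t/2}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of Theorems \ref{thm:central} and \ref{thm:betti}}\label{sec:main}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Throughout this section, $d$ is larger than a suitable absolute constant. Suppose first that $n=2p \geq 4$. Write $E:=E_p$, $V:=V_p$, $r:=r_p$, and $\rho:=\binom{2p}{p}$. We begin by realizing a flexible network inside the family of forms $B_F$ on $V$.

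\begin{proposition}\label{prop:curve}
There are a flexible network, a finite set $Y \subseteq \nP^n$, distinct points $x_v \notin Y$ with isomorphisms $E_{x_v} \cong \Lambda$ indexed by the vertices, and functionals $F_e \in S_{2d+1}^{\vee}$ indexed by the edges, with the following properties.\\
$(1)$ The set $Y \cup \{x_v\}_v$ is independent for $E$ and has $O(n^7d)$ points.\\
$(2)$ If $\alpha, \beta \in V$ vanish on $Y$, then $F_e(\alpha \wedge \beta)=\Phi_e\big((\alpha(x_v))_v, (\beta(x_v))_v\big)$ for every edge $e$.
\end{proposition}

\begin{proof}
Take the graph of the network in Proposition \ref{prop:network}. For each vertex $v$, take a chain $X_v$ of $1+\deg v$ rational normal curves. Mark a point $x_v$ on its first component and an attaching point on each of the others, one for each edge at $v$. For each edge $e \colon u \to v$, join its attaching points on $X_u$ and $X_v$ by a chain $X_e$ of length $n^2$, and single out one component $C_e$ of $X_e$. Let $X$ be the union of all these curves. It has $\nu=O(n^6)$ components. We call the prescribed intersection points \emph{nodes}, and we call the nodes and the $x_v$ \emph{special}. Each component has at most three special points.

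We may first choose the special points freely and then choose each component through its special points. So such configurations, together with frames $M_{x_v} \cong U$, form an irreducible family, and we take a general member. For $e \colon u \to v$, let $g_e \in \GL(U)$ represent the transport from $x_u$ to $x_v$ through $X_u$, $X_e$, and $X_v$. When the $X_v$ are fixed, the chains $X_e$ vary independently. By Lemma \ref{lem:transport}, the classes of the $g_e$ form a general tuple of elements of $\PGL(U)$. By Lemma \ref{lem:flexible} $(1)$, the network with these labels is flexible. The frames and a choice of coordinates for the $x_v$ give $E_{x_v} \cong \Lambda$.

\medskip

We claim that every collection of sections of $E$ on the components of $X$ that agree at the nodes comes from $V$. The nodes are general points, and there are fewer than $\dim S_d$ of them by Lemma \ref{lem:binomial}. Since $E(-d)$ is globally generated, we can prescribe the values of a section at the nodes. Now fix a component $C$, let $\Delta \subseteq C$ be the divisor of its $k \leq 3$ nodes, and let $I \subseteq S$ be the ideal of the union of the other components. It remains to show that
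\begin{equation}\label{eq:onC}
I_d \otimes \wedge^{p+1}W \longrightarrow H^0(C, E|_C(-\Delta))
\end{equation}
is surjective.

Put $t:=\lfloor d/2 \rfloor-6$, and consider the forms of degree $t$ vanishing on all other components that share no node with $C$. They have codimension at most $\nu(nt+1)$ in $S_t$, which is less than $\dim S_t - \dim S_{t-1}=\frac{n}{n+t}\dim S_t$ by Lemma \ref{lem:binomial}. So they have no common factor, and their base locus has codimension at least two. The curve $C$ is general and is chosen independently of those components, so it misses this locus. A component sharing a node with $C$ is cut out by quadrics. As $n \geq 3$, two general rational normal curves through a point meet only there and have distinct tangents. Multiplying the above forms of degree $t$ by three quadrics, we see that $I_{t+6}$ has base scheme exactly $\Delta$ on $C$. Its restriction thus contains two coprime sections of $\sO_{\nP^n}(t+6)|_C(-\Delta)$. Two coprime binary forms of degree $l$ generate all forms of degree at least $2l-1$. Since $C$ is projectively normal and $2(t+6) \leq d$, it follows that $I_d$ surjects onto
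$$
H^0(C, \sO_{\nP^n}(d)|_C(-\Delta)) = H^0(\nP^1, \sO_{\nP^1}(nd-k)).
$$
Now restrict (\ref{eq:koszul}) with $q=p$ to $C$, and twist it by this line bundle. As $H^1(\nP^1, \sO_{\nP^1}(nd-k-p-1))=0$, the map (\ref{eq:onC}) is surjective. This proves the claim.

\medskip

On each component $C$, we have $E|_C \cong \sO_{\nP^1}(m)^{\oplus \rho}$ with $m:=nd+p$. Let $Y$ consist of $m-1$ general points on each $C_e$ and $m$ general points on every other component. A section of $E|_C$ can be prescribed arbitrarily at $m+1$ points. Removing the $C_e$ from the dual graph of $X$ leaves disjoint trees, each containing exactly one $x_v$. Given values on $Y \cup \{x_v\}_v$, we extend them over each tree, one component at a time, starting from $x_v$. We then extend over each $C_e$ using its two nodes and its $m-1$ points of $Y$. By the claim, this proves $(1)$.

\medskip

Suppose that $\alpha \in V$ vanishes on $Y$. On a component carrying $m$ points of $Y$, it is a fixed binary form of degree $m$ times a constant vector. So its values at two special points of this component correspond under $\wedge^p$ of the transport, up to a nonzero scalar independent of $\alpha$. Consider an edge $e \colon u \to v$, and trivialize $M|_{C_e} \otimes \sO_{\nP^1}(1)$ by transport to $M_{x_v} \cong U$. Choose coordinates $z_0, z_1$ on $C_e$ such that $z_1$ vanishes at the node on the side of $u$ and $z_0$ vanishes at the other node. Let $f$ be the equation of the $m-1$ points of $Y$ on $C_e$. After rescaling $z_0$ and $z_1$, we have
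$$
\alpha|_{C_e}=f \cdot \big(z_0 \, g_e\alpha(x_u)+z_1 \, \alpha(x_v)\big)
$$
for all such $\alpha$. Thus $(\alpha \wedge \beta)|_{C_e}$ is a combination of $f^2z_0^2, f^2z_0z_1, f^2z_1^2$. Up to a nonzero constant, the middle coefficient is $\langle g_e\alpha(x_u), \beta(x_v) \rangle + \langle \alpha(x_v), g_e\beta(x_u) \rangle$. Choose a functional on $H^0(C_e, \sO_{\nP^n}(2d+1)|_{C_e})$ that extracts this coefficient, and compose it with the restriction map from $S_{2d+1}$. This gives $F_e$ satisfying $(2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:central}]
By (\ref{eq:r_q}), we have $\dim V_p=\binom{l+p}{p}\binom{l-1}{p}$ with $l:=p+d+1$. By Lucas' theorem, this is odd exactly when every binary digit $1$ of $p$ is absent from $l$ and present in $l-1$. Equivalently, $l$ is divisible by a power of $2$ greater than $p$. So $(p,d)$ is exceptional exactly when $B_F$ is a skew-symmetric form on a space of odd dimension. By Lemma \ref{lem:flattening} $(2)$ and semicontinuity, it suffices to find one $F$ with $\corank B_F=0$ for $p$ even and with $\corank B_F \leq 1$ for $p$ odd.

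For $p=1$, this is classical \cite{BE}. If $d$ is odd, take the submaximal Pfaffians of a general skew-symmetric matrix of quadrics of size $d+2$. If $d$ is even, first border that matrix by a row and a column of general linear forms. The Pfaffians define an Artinian Gorenstein algebra of socle degree $2d+1$ with no relations of degree $d$, and $\kappa_{2,d}$ is $0$ and $1$, respectively. From now on, let $p \geq 2$.

\medskip

With the notation of Proposition \ref{prop:curve}, put $Z:=Y \cup \{x_v\}_{v \neq 0}$ and $b:=|Z|$. There is an absolute constant $a$ with $10b \leq n^ad$, and we apply Theorem \ref{thm:interpolation} with this $a$, so that $\varepsilon \leq 1/(10b)$. By Lemma \ref{lem:binomial}, we have $r \geq 360b^2$. Then $k:=\lceil 2r/(8b+1) \rceil$ satisfies
\begin{equation}\label{eq:k}
4kb \leq \Big(1-\frac{1}{10b}\Big)r~~\text{ and }~~k(4b+1) \geq \Big(1+\frac{1}{10b}\Big)r.
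\end{equation}
Take general $\gamma_1, \ldots, \gamma_{4k} \in \SL(W)$, and use $\gamma_i$ to identify $E_{\gamma_i x_v}$ with $\Lambda$. By Theorem \ref{thm:interpolation}, the $4kb$ points of $\bigcup \gamma_i Z$ are independent. Let $N \subseteq V$ be the space of sections vanishing at these points, and let $\pi_i \colon N \to \Lambda$ be the evaluation at $\gamma_i x_0$. As $\rho \geq 6$, the first inequality in (\ref{eq:k}) gives
$$
\dim N=\rho(r-4kb) \geq \frac{\rho r}{10b} \geq \frac{4\rho k}{10} \geq 2k.
$$

Any $k$ of the $\pi_i$ are jointly injective. To see this, note that four general translates of $Z \cup \{x_0\}$ are independent by Theorem \ref{thm:interpolation}. Deleting three of the four translates of $x_0$ leaves an independent set of $4b+1$ points. By Theorem \ref{thm:interpolation} and (\ref{eq:k}), no nonzero section vanishes on $k$ general translates of this set. This gives one tuple $(\gamma_i)$ and one set of $k$ indices for which no nonzero section vanishes on all $\gamma_i Z$ and at the $k$ corresponding points $\gamma_i x_0$. By openness and symmetry, a general tuple has this property for every set of $k$ indices.

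Lemma \ref{lem:parity} now provides forms $Q_i$ with $\corank(\sum \pi_i^*Q_i) \leq \delta$. Replacing them one at a time by Lemma \ref{lem:flexible} $(2)$, we find admissible weights $h(1), \ldots, h(4k)$ with
\begin{equation}\label{eq:onN}
\corank\Big(\sum_i \pi_i^*Q_{h(i)}\Big) \leq \delta.
\end{equation}

\medskip

It remains to produce $F$. Let $V' \subseteq V$ be the space of sections vanishing on $\bigcup \gamma_i Y$, and write $V'=N \oplus N'$. By independence, evaluation at the points $\gamma_i x_v$ with $v \neq 0$ identifies $N'$ with $\bigoplus_i \bigoplus_{v \neq 0} \Lambda$. Let $c(e) \in \{1,2\}$ be the number of internal endpoints of $e$, and put
$$
G_t:=\sum_{i}\sum_e t^{-c(e)} h(i)_e \, \gamma_i F_e \in S_{2d+1}^{\vee}.
$$
Pull back $B_{G_t}|_{V'}$ by the automorphism of $V'$ that is $1$ on $N$ and $t$ on $N'$. By Proposition \ref{prop:curve} $(2)$, the result converges as $t \to 0$ to the form $\sum_i \Phi_{h(i)}$ on $N \oplus N'$. Here the argument of $\Phi_{h(i)}$ at the vertex $0$ is $\pi_i$ of the $N$-component, and its internal arguments are the $i$-th part of the $N'$-component. The limit is nondegenerate on $N'$, and its Schur complement is the form in (\ref{eq:onN}). Hence we can fix $t \neq 0$ with $\corank(B_{G_t}|_{V'}) \leq \delta$.

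Finally, let $G \in S_{2d+1}^{\vee}$ be a sum of evaluations at the points of $\bigcup \gamma_i Y$. Then $B_G$ is the pullback of a nondegenerate form on the direct sum of the fibers of $E$ at these points. The evaluation map is surjective, so $\ker B_G=V'$. By (\ref{eq:corank}), the functional $F:=G+t'G_t$ has $\corank B_F \leq \delta$ for general $t'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:betti}]
It suffices to show that $K_{q+1,d}(A)=0$ for $q>n/2$. Indeed, for $q<n/2$ the pairing $V_q \times V_{n-q} \to \nC$ then has no right kernel, so Lemma \ref{lem:flattening} gives $\kappa_{q+1,d}(A)=\binom{n}{q}(r_q-r_{n-q})$. This is the stated formula, and $q=n/2$ is covered by Theorem \ref{thm:central}.

For even $n$, the vanishing follows from Theorem \ref{thm:central} and Lemma \ref{lem:flattening} $(3)$. For $n=1$, the algebra $A$ is a complete intersection of degrees $d+1, d+2$, and the case $n=3$ is contained in \cite[Proposition 3.13]{MM}. Let $n=2p-1 \geq 5$, and put $\varepsilon:=1/(n^2d)$. We have $r_{p-1}/r_p=1+1/(p+d)$ and $1/(p+d) \geq 5\varepsilon$. Thus
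$$
(1-\varepsilon)r_{p-1}-(1+\varepsilon)r_p \geq 2\varepsilon r_p \geq 1
$$
by Lemma \ref{lem:binomial}. By Theorem \ref{thm:interpolation} with $Z$ a point, there is a finite set at which the evaluation map is injective on $V_p$ and surjective on $V_{p-1}$. If $F$ is a sum of evaluations at its points, then $B_F \colon V_p \times V_{p-1} \to \nC$ has no left kernel. So $K_{p+1,d}(A)=0$ for general $F$, and Lemma \ref{lem:flattening} $(3)$ finishes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm:interpolation}}\label{sec:interpolation}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We keep the notation of Theorem \ref{thm:interpolation}. In this section, $V:=V_q^{\vee}$, $r:=r_q$, and $D:=\binom{n+d}{n}$, so that $D \leq r \leq (n+1)D$. Let $L \subseteq V$ be the space of functionals that factor through the restriction to $Z$. As $Z$ is independent, $\dim L=b\binom{n}{q}$ and $\dim L/\dim V=b/r$. We have to show that $j$ general translates of $L$ are linearly independent if $jb \leq (1-\varepsilon)r$ and span $V$ if $jb \geq (1+\varepsilon)r$.

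\medskip

The first lemma is due to Blomenhofer--Casarotti \cite{BC}, extending ideas of \AA dlandsvik \cite{Adlandsvik} and Nenashev \cite{Nenashev}. We recall its short proof.

\begin{lemma}\label{lem:stationarity}
Put $l:=\dim L$. Then $j$ general translates of $L$ are independent if $j \leq r/b-l$ and span $V$ if $j \geq r/b+l$.
\end{lemma}

\begin{proof}
Let $a_j$ be the dimension of $L \cap \sum_{i \leq j} \gamma_i L$ for general $\gamma_i$. Suppose that $a_j=a_{j+1}>0$. Then $L \cap \sum_{i \leq j+1} \gamma_i L$ does not change when one summand is omitted. It is thus independent of each $\gamma_i$, so it is a fixed subspace $J \neq 0$. It follows that $\gamma J \subseteq \sum_{i \leq j} \gamma_i L$ for general $\gamma, \gamma_1, \ldots, \gamma_j$. As $V$ is irreducible, $j$ general translates span $V$. Now let $j_0$ be the largest number of independent translates. Then $a_{j_0} \geq 1$, and $a_j \leq l$ for all $j$, so $j_0+l-1$ general translates span $V$. Hence $j_0 \leq r/b \leq j_0+l-1$, which gives both assertions.
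\end{proof}

For small $d$, we choose the translates at random from a large pool of almost orthogonal ones. The next lemma is a Bernoulli analogue of the estimates of Haagerup--Thorbj{\o}rnsen \cite{HT} for Gaussian matrices with operator coefficients. As in their work, the point is that $\dim V$ may be exponentially large.

\begin{lemma}\label{lem:sampling}
Let $0<\eta \leq 1$, let $\ell \geq 2$ be an integer, and put $\theta:=\eta/(8\ell)$. Let $L_1, \ldots, L_m$ be subspaces of a Hermitian space $V$ whose orthogonal projections satisfy $\|P_iP_j\| \leq \theta$ for $i \neq j$, and put $H:=\theta \sum_i P_i$. Select each $L_i$ independently with probability $\theta$. Then each of the following fails with probability at most $\dim V \cdot \exp(-\eta^2\ell/144)$.\\
$(1)$ If $1+\eta \leq H \leq 2$, then the selected subspaces span $V$.\\
$(2)$ If $H \leq 1-\eta$, then the selected subspaces are linearly independent.
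\end{lemma}

\begin{proof}
Let $\xi_i \in \{0,1\}$ indicate whether $L_i$ is selected. Consider the random map $R \colon V \to \bigoplus_{\xi_i=1} L_i$ with components $P_i$. We need $R$ to be injective in $(1)$ and $R^*$ to be injective in $(2)$. We regard $R$ as an operator $\sH \to \sH'$ between the $L^2$-spaces of random vectors in its source and its target. The functions $\chi_T:=\prod_{i \in T}(\xi_i-\theta)/\sqrt{\theta(1-\theta)}$ for $T \subseteq \{1, \ldots, m\}$ form an orthonormal basis of the scalar functions. For fixed $i$, the functions $\chi_{i,T}:=\xi_i\chi_{T \setminus i}/\sqrt{\theta}$ with $T \ni i$ form an orthonormal basis of those supported on $\{\xi_i=1\}$. Thus
$$
\sH=\bigoplus_T \chi_T V~~\text{ and }~~\sH'=\bigoplus_T \bigoplus_{i \in T} \chi_{i,T} L_i.
$$
We call $|T|$ the \emph{level}. Multiplying $\chi_T$ by $\xi_i$, we find $R=R_0+R_1$, where
$$
R_0(\chi_Tv)=\sqrt{\theta}\sum_{i \notin T} \chi_{i,T \cup i}P_iv~~\text{ and }~~R_1(\chi_Tv)=\sqrt{1-\theta}\sum_{i \in T}\chi_{i,T}P_iv.
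$$
So $R_0$ raises the level by one and $R_1$ preserves it. Both $R_0^*R_0$ and $R_1R_1^*$ preserve the summands indexed by $T$. On such a summand, $R_0^*R_0$ is $H-\theta\sum_{i \in T}P_i$, and $R_1R_1^*$ is $1-\theta$ times the block matrix $(P_iP_j)_{i,j \in T}$. The latter has identity blocks on the diagonal and blocks of norm at most $\theta$ elsewhere. Hence $\|R_0\|^2 \leq \|H\|$, and on levels at most $\ell$ we have
$$
R_0^*R_0 \geq H-\eta/8~~\text{ and }~~1-\eta/4 \leq R_1R_1^* \leq 1+\eta/8.
$$
Let $\psi$ be a unit vector of level at most $\ell$, in $\sH$ for $(1)$ and in $\sH'$ for $(2)$. Then
$$
\begin{array}{ll}
\eta/4 \leq \sqrt{1+7\eta/8}-\sqrt{1+\eta/8} \leq \|R\psi\| \leq 3 & \text{in case $(1)$;}\\[3pt]
\eta/4 \leq \sqrt{1-\eta/4}-\sqrt{1-\eta} \leq \|R^*\psi\| \leq 3 & \text{in case $(2)$.}
\end{array}
$$

Put $K:=R^*R$ in case $(1)$ and $K:=RR^*$ in case $(2)$. The compression of $K$ to levels at most $\ell$ has spectrum in $[\eta^2/16, 9]$, and $K$ raises the level by at most one. If $\psi$ has level at most one, then $(1-K/9)^{\ell-1}\psi$ can be computed with this compression. Since $K$ acts outcome by outcome, the projection $P_{\ker}$ onto the kernel of the random matrix $K$ satisfies
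$$
\nE\|P_{\ker}\psi\|^2 \leq \nE\|(1-K/9)^{\ell-1}\psi\|^2 \leq \exp(-\eta^2\ell/144) \, \nE\|\psi\|^2.
$$
In case $(1)$, sum this over an orthonormal basis of constant vectors $\psi \in V$. In case $(2)$, sum it over the vectors $\xi_i v$ in the $i$-th summand, for all $i$ and all $v$ in an orthonormal basis of $L_i$. Their expected squared norms add up to $\operatorname{tr} H \leq \dim V$. In both cases, we obtain $\nE \dim \ker K \leq \dim V \cdot \exp(-\eta^2\ell/144)$.
\end{proof}

Fix a Hermitian metric on $W$. Dualizing the surjection $S_d \otimes \wedge^{q+1}W \to V_q$ embeds $V$ in $S_d^{\vee} \otimes \wedge^{q+1}W^{\vee}$, and we give $V$ the induced $\SU(W)$-invariant metric. Write $P_L$ for the orthogonal projection onto $L$.

\begin{lemma}\label{lem:coherence}
Put $k:=500$, and assume that $k \leq d \leq n$. If $\gamma \in \SU(W)$ is Haar distributed and $\theta>0$, then $\|P_LP_{\gamma L}\|>\theta$ has probability at most $b^2(b/\theta)^{2k}(1+kd)^k/D^3$.
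\end{lemma}

\begin{proof}
Let $Z_d \subseteq S_d^{\vee}$ be the span of the evaluations at the points of $Z$. Then $L \subseteq Z_d \otimes \wedge^{q+1}W^{\vee}$ and $\dim Z_d \leq b$. So $\|P_LP_{\gamma L}\| \leq b \max |(u, \gamma v)|$, where $u,v$ run over an orthonormal basis of $Z_d$. By Markov's inequality, it suffices to show that
\begin{equation}\label{eq:moment}
\nE|(u, \gamma v)|^{2k} = \nE|(u^{\otimes k}, \gamma v^{\otimes k})|^2 \leq (1+kd)^k/D^3
\end{equation}
for unit vectors $u,v \in S_d^{\vee}$. The average of the projections onto the lines $\nC \gamma v^{\otimes k}$ is an invariant positive semidefinite operator of trace one. Its eigenspaces are submodules. So its norm, which bounds the expectation in (\ref{eq:moment}), is at most $1/\mu$, where $\mu$ is the least dimension of an irreducible summand of $S_d^{\otimes k}$.

Such a summand is a Schur module whose diagram has $kd$ boxes and at most $k$ rows. Write a weakly increasing word of length $kd$ in the letters $1, \ldots, n+2-k$ into the diagram row by row, and add $i-1$ to the entries of the $i$-th row. Different words give different semistandard tableaux with entries at most $n+1$. Hence
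$$
\mu \geq \binom{n+1-k+kd}{kd} \geq (1+kd)^{-k}\binom{n+kd}{kd}.
$$
With $x:=n/d \geq 1$, we have $D \leq (e(1+x))^d$ and
$$
\binom{n+kd}{kd}=\prod_{i=1}^{kd}\Big(1+\frac{n}{i}\Big) \geq \prod_{t=1}^k\Big(1+\frac{x}{t}\Big)^d \geq \Big(\frac{(1+x)^3}{6} \cdot \frac{k+1}{4}\Big)^d \geq D^3,
$$
since $501/24>e^3$. This proves (\ref{eq:moment}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:interpolation}]
If $d \geq n$, then Lemma \ref{lem:binomial} gives $\varepsilon r \geq 2^nb^2 \geq b \dim L$, and the theorem follows from Lemma \ref{lem:stationarity}. Assume that $d \leq n$. Then $\dim V \leq 2^n\binom{n+d+1}{n} \leq 2^{3n+1}$. Put
$$
\eta:=\frac{\varepsilon}{4},~~~\ell:=\Big\lceil \frac{432n}{\eta^2} \Big\rceil,~~~\theta:=\frac{\eta}{8\ell},~~~m:=\Big\lceil \frac{(1 \pm 2\eta)r}{\theta b} \Big\rceil,
$$
where the upper sign is used for spanning and the lower sign for independence. The numbers $b$, $1/\eta$, $1/\theta$, and $m/D$ are bounded by a power of $n$ whose exponent depends only on $a$. As $b \leq r$, the number $x:=\theta mb/r$ is within $\theta$ of $1 \pm 2\eta$.

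\medskip

Choose $\gamma_1, \ldots, \gamma_m \in \SU(W)$ independently from the Haar measure, and put $P_i:=P_{\gamma_i L}$. By Lemma \ref{lem:coherence}, the probability that $\|P_iP_j\|>\theta$ for some $i \neq j$ is at most $n^c/D$, where $c$ depends only on $a$. This is less than $1/2$ by Lemma \ref{lem:binomial}. By Schur's lemma, $\nE \sum P_i$ is the scalar $\lambda:=mb/r \geq 1/(2\theta)$. The matrix Chernoff inequality \cite[Theorem 1.1]{Tropp} says that for independent random operators $0 \leq P_i \leq 1$ with this expected sum and for $0 \leq t \leq 1$, the probability of $\|\sum P_i-\lambda\|>t\lambda$ is at most $2\dim V \cdot \exp(-t^2\lambda/3)$. For $t=\eta/4$, we have $t^2\lambda/3 \geq \eta\ell/12 \geq 36n$, so this probability is also less than $1/2$. Hence we can fix the $\gamma_i$ so that $\|P_iP_j\| \leq \theta$ for $i \neq j$ and $H:=\theta\sum P_i$ satisfies
$$
\|H-(1 \pm 2\eta)\| \leq \eta x/4+\theta \leq \eta.
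$$

\medskip

Now select each $\gamma_i L$ with probability $\theta$. By Lemma \ref{lem:sampling}, the selected translates span $V$ (upper sign) or are independent (lower sign), except with probability at most $2^{3n+1}e^{-3n}<1/2$. Let $j'$ be the number of selected translates. Then $j'b/r$ has mean $x$ and variance at most $2b/r$. By Chebyshev's inequality and Lemma \ref{lem:binomial}, it is within $\eta$ of $x$ except with probability at most $2b/(r\eta^2)<1/2$. So there is a spanning family of translates with $j'b \leq (1+\varepsilon)r$, and there is an independent family with $j'b \geq (1-\varepsilon)r$. Spanning is preserved when translates are added, and independence is preserved when translates are removed. Both conditions are Zariski open, so the theorem follows.
\end{proof}

\begin{remark}\label{rem:open}
All constants above can be computed, but we have not tried to make them small. The method cannot reach the smallest socle degrees in its present form: the set in Proposition \ref{prop:curve} has on the order of $n^7$ points for fixed $d$, whereas an independent set has at most $r_p=O(n^d)$ points. Since $d=1$ is covered by Voisin's theorem, the question that remains is whether Theorems \ref{thm:central} and \ref{thm:betti} hold for the finitely many values $2 \leq d < d_0$.
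\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}

\bibitem{Adlandsvik} B. \AA dlandsvik, \textit{Varieties with an extremal number of degenerate higher secant varieties}, J. Reine Angew. Math. \textbf{392} (1988), 16--26.

\bibitem{BC} A. T. Blomenhofer and A. Casarotti, \textit{Nondefectivity of invariant secant varieties}, arXiv:2312.12335.

\bibitem{Boij} M. Boij, \textit{Betti numbers of compressed level algebras}, J. Pure Appl. Algebra \textbf{134} (1999), 111--131.

\bibitem{BDDR} M. Boij, E. De Negri, A. De Stefani, and M. E. Rossi, \textit{On the rate of generic Gorenstein $K$-algebras}, arXiv:2304.14842.

\bibitem{BE} D. Buchsbaum and D. Eisenbud, \textit{Algebra structures for finite free resolutions, and some structure theorems for ideals of codimension $3$}, Amer. J. Math. \textbf{99} (1977), 447--485.

\bibitem{HT} U. Haagerup and S. Thorbj{\o}rnsen, \textit{Random matrices and $K$-theory for exact $C^*$-algebras}, Doc. Math. \textbf{4} (1999), 341--450.

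\bibitem{HS} A. Hirschowitz and C. Simpson, \textit{La r\'esolution minimale de l'id\'eal d'un arrangement g\'en\'eral d'un grand nombre de points dans $\nP^n$}, Invent. Math. \textbf{126} (1996), 467--503.

\bibitem{Iarrobino} A. Iarrobino, \textit{Compressed algebras: Artin algebras having given socle degrees and maximal length}, Trans. Amer. Math. Soc. \textbf{285} (1984), 337--378.

\bibitem{Kunte} M. Kunte, \textit{Gorenstein modules of finite length}, arXiv:0807.2956.

\bibitem{LO} J. M. Landsberg and G. Ottaviani, \textit{Equations for secant varieties of Veronese and other varieties}, Ann. Mat. Pura Appl. \textbf{192} (2013), 569--606.

\bibitem{Lovasz} L. Lov\'asz, \textit{Selecting independent lines from a family of lines in a space}, Acta Sci. Math. (Szeged) \textbf{42} (1980), 121--131.

\bibitem{MM} J. Migliore and R. M. Mir\'o-Roig, \textit{On the minimal free resolution of $n+1$ general forms}, Trans. Amer. Math. Soc. \textbf{355} (2003), 1--36.

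\bibitem{MMN} J. Migliore, R. M. Mir\'o-Roig, and U. Nagel, \textit{Minimal resolution of relatively compressed level algebras}, J. Algebra \textbf{284} (2005), 333--370.

\bibitem{Nenashev} G. Nenashev, \textit{A note on Fr\"oberg's conjecture for forms of equal degrees}, C. R. Math. Acad. Sci. Paris \textbf{355} (2017), 272--276.

\bibitem{Tropp} J. Tropp, \textit{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. \textbf{12} (2012), 389--434.

\bibitem{Valiant} L. Valiant, \textit{Completeness classes in algebra}, Proc. 11th ACM Symposium on Theory of Computing (1979), 249--261.

\bibitem{Voisin1} C. Voisin, \textit{Green's generic syzygy conjecture for curves of even genus lying on a K3 surface}, J. Eur. Math. Soc. \textbf{4} (2002), 363--404.

\bibitem{Voisin2} C. Voisin, \textit{Green's canonical syzygy conjecture for generic curves of odd genus}, Compos. Math. \textbf{141} (2005), 1163--1190.

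\end{thebibliography}

\end{document}
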